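\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathbf F}
\newcommand{\M}{\mathbf M}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bL}{\mathbf L}
\newcommand{\bc}{\mathbf c}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\br}{\mathbf r}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

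\begin{document}

\title[Evaporation through an inert gas]{Evaporation through an inert gas:\\ the nonlinear Maxwell--Stefan limit of the stationary multi-species Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a mixture of $N-1$ vapours and one inert gas between two plane condensed phases, described by the stationary Boltzmann equation with cutoff hard or Maxwellian potentials. The masses, wall temperatures and saturation pressures are arbitrary. We prove that solutions exist once the column of inert gas is thicker than a fixed number of mean free paths. As the Knudsen number vanishes, they converge along subsequences to solutions of the fully nonlinear Maxwell--Stefan system with Soret and Dufour effects. The same is true of every family of solutions with bounded entropy and seventh moment. When the amount of inert gas also vanishes, this gas gathers in a layer at the condensing wall. We identify the layer and the exact asymptotics of the evaporation rate. For thick columns, this proves the ghost effect predicted by Aoki, Takata and Kosuge: an infinitesimal amount of inert gas has a finite effect on the flow. The proof uses entropy production and compactness, and no asymptotic expansion.
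\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider $N\ge2$ monatomic gases with masses $m_1,\dots,m_N>0$ in the slab $0<x<1$. A steady state is a vector $\F=(F_1,\dots,F_N)$ of nonnegative functions of $(x,v)\in[0,1]\times\R^3$ such that
\begin{equation}\label{BE}
v_1\partial_xF_i=\frac1\eps Q_i(\F,\F),\qquad Q_i(\F,\F)=\sum_{k=1}^NQ_{ik}(F_i,F_k),
\end{equation}
where $\eps>0$ is the Knudsen number. The collision operators are
\[
Q_{ik}(F_i,F_k)=\int_{\R^3\times\mathbb S^2}B_{ik}\,\big(F_i'F_{k*}'-F_iF_{k*}\big)\dd v_*\dd\sigma .
\]
Primes and stars denote evaluation at $v'$, $v_*'$ and $v_*$, where, with $z=v-v_*$,
\[
v'=v-\frac{m_k}{m_i+m_k}\big(z-|z|\sigma\big),\qquad v_*'=v_*+\frac{m_i}{m_i+m_k}\big(z-|z|\sigma\big).
\]
We make two assumptions on the kernels. They cover hard spheres of any diameters and cutoff Maxwellian molecules.
\begin{enumerate}
\item[(H1)] $B_{ik}=|z|^\gamma\,b_{ik}(\sigma\cdot z/|z|)$ for some $\gamma\in[0,1]$.
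\item[(H2)] $b_{ik}=b_{ki}$ is continuous and positive on $[-1,1]$.
\end{enumerate}

Set $E_i=m_i|v|^2/2$ and $\cM_i^T=(m_i/2\pi T)^{3/2}e^{-E_i/T}$. The wall $x=a$, $a\in\{0,1\}$, has temperature $T_a>0$ and emits Maxwellians:
\begin{equation}\label{BC}
F_i(0,v)=\frac{p_i^0}{T_0}\cM_i^{T_0}\quad(v_1>0),\qquad F_i(1,v)=\frac{p_i^1}{T_1}\cM_i^{T_1}\quad(v_1<0).
\end{equation}
The species $i<N$ are vapours, and their saturation pressures $p_i^a>0$ are given. We call $(p_1^a,\dots,p^a_{N-1},T_a)_{a=0,1}$ the \emph{wall data}, and we write $P^a=\sum_{i<N}p_i^a$. Species $N$ is inert. It is diffusely reflected and its total amount $\bar n>0$ is given, so the numbers $p_N^0,p_N^1\ge0$ are unknowns, subject to
\begin{equation}\label{inert}
\int_{\R^3}v_1F_N\dd v=0,\qquad\int_0^1\!\!\int_{\R^3}F_N\dd v\dd x=\bar n .
\end{equation}
The ratio $\Gamma=\bar n/\eps$ measures the thickness of the inert column in mean free paths.

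This is the kinetic form of Stefan's problem of evaporation through a stagnant gas \cite{Ste}. For small $\eps$ one expects a constant pressure $P$ and small fluxes, $\eps j_i$ for species $i$ and $\eps j_E$ for the energy. The mole fractions $c_i$ and the temperature $T$ should then solve the Maxwell--Stefan system
\begin{gather}
T^{1-\gamma/2}\Big(c_i'+c_i\chi_i(\bc)\frac{T'}T\Big)=-\sum_{k\ne i}f_{ik}(\bc)\,(c_kj_i-c_ij_k),\qquad1\le i\le N,\label{MS1}\\
j_E=T\sum_{i=1}^N\Big(\frac52+\chi_i(\bc)\Big)j_i-\kappa(\bc)\,T^{1-\gamma/2}\,T'.\label{MS2}
\end{gather}
Here primes are space derivatives. The frictions $f_{ik}=f_{ki}$, the thermal diffusion ratios $\chi_i$ and the conductivity $\kappa>0$ are the Chapman--Enskog coefficients \cite{Gio}. We define them in Appendix~\ref{AppA}.

The Maxwell--Stefan law was obtained formally from the Boltzmann equation in \cite{BGS,HS}. Bondesan and Briant \cite{BB} proved on the torus that the Boltzmann solution stays near a Maxwellian built on a Maxwell--Stefan solution. Their concentrations are within $O(\eps)$ of constants. As they point out, the fluid part of the remainder has the same size, so their theorem is a stability result and does not identify a limit. The non-isothermal extension \cite{CJL} is set in the same regime. The nonlinearity of \eqref{MS1} only appears when the concentrations vary by order one.

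For the problem \eqref{BE}--\eqref{inert} with $N=2$, Aoki, Takata and Kosuge \cite{ATK} found two continuum limits by formal and numerical analysis; see also \cite{TA,ATT}. If $\bar n$ is fixed, the flow stops, but its first-order term still shapes the density and the temperature. If $\bar n$ is of order $\eps$, the inert gas disappears in the limit, yet it changes the vapour flow by a finite amount. Takata and Golse \cite{TG} studied related slowly varying layers for two vapours by asymptotic analysis, and Babovsky \cite{Bab} studied the inert layer for discrete velocity models. The closest rigorous result that we know is due to Brull \cite{Bru1}. He justified a Hilbert expansion for a binary mixture in the first regime, when the data of the two walls are close to each other. He also constructed $L^1$ solutions at fixed Knudsen number \cite{Bru2}. For one species, see \cite{ELM,EGMW}.

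We remove the smallness of the data, allow any number of species and any masses, and treat the whole range $\Gamma_0\eps\le\bar n\le\Lambda$ at once. To our knowledge, neither the limit for large data nor the regime $\bar n\to0$ had been proved. Three ideas come from earlier work. The square roots of the densities are used as in the entropy method for incompressible limits \cite{BGL,GSR}. The compactness of the gain term goes back to Lions \cite{Lio}, and we adapt the Fourier argument of \cite{BD}. Existence rests on the continuation principle of Leray, Schauder and Browder \cite{Bro,Maw}.

Section~\ref{S2} states the results. Section~\ref{S3} lists the structural lemmas and deduces the theorems from them. These lemmas are proved in Section~\ref{S4} and Appendix~\ref{AppA}. Appendix~\ref{AppB} treats Maxwellian molecules.

\section{Main results}\label{S2}

\subsection{Notations and conventions}
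Bold letters denote $N$-vectors, and functions of vectors are taken componentwise. Let $\jv=(1+|v|^2)^{1/2}$ and $\|\F\|_{L^1_p}=\sum_i\int|F_i|\jv^p\dd v$. We write $\cH=L^2(\jv^\gamma\mathrm dv)^N$, and $\langle\cdot,\cdot\rangle$ is the unweighted $L^2$ pairing. We split $Q_i(\F,\F)=Q_i^+(\F,\F)-\nu_i[\F]F_i$. The measure $\mathrm d\omega_{ik}=B_{ik}\dd\sigma\dd v_*\dd v$ is invariant under the exchange of pre- and post-collisional variables. We set
\[
\lambda_{ik}=\int_{\mathbb S^2}b_{ik}(\sigma_1)(1-\sigma_1)\dd\sigma,\qquad\text{so that}\qquad\int_{\mathbb S^2}B_{ik}\,(z-|z|\sigma)\dd\sigma=\lambda_{ik}|z|^\gamma z .
\]

A \emph{Maxwellian} is a vector $(n_i\cM_i^T(v-u))_i$ with $n_i\ge0$ and $\sum_in_i>0$. For $\bc$ in the closed simplex $\{c_i\ge0,\ \sum_ic_i=1\}$, we write $\M[P,\bc,T]=(Pc_i\cM_i^T/T)_i$.

A \emph{solution} is a nonnegative $\F\in C([0,1];L^1(\R^3))^N$ that is even in $v_2$ and $v_3$, is Lipschitz in $x$ for a.e.\ $v$, satisfies \eqref{BE}--\eqref{inert}, and is bounded by some Gaussian in $v$. This Gaussian may depend on the solution. We set $n_i=\int F_i\dd v$. By the conservation laws, the quantities
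\[
J_i=\int v_1F_i\dd v,\qquad P=\sum_i\int m_iv_1^2F_i\dd v,\qquad J_E=\sum_i\int v_1E_iF_i\dd v
\]
do not depend on $x$. We put $J=\sum_iJ_i$, $j=\sum_ij_i$ and $\varphi=\sum_i|J_i|+|J_E|$.

Let $\cK_A$ be the set of nonnegative $\F(v)$, even in $v_2$ and $v_3$, such that
\[
\sum_i\int F_i\big(\jv^7+|\log F_i|\big)\dd v\le A .
\]
This set is uniformly integrable, and $L^1$ convergence within it implies $L^1_6$ convergence. A sequence of solutions is \emph{admissible} if $\F(x,\cdot)\in\cK_A$ for one constant $A$, all $x$ and all its terms. We do not write the index of sequences.

\subsection{Statement of the results and strategy}
Throughout, (H1)--(H2) hold and the wall data are arbitrary.

\begin{theorem}[Existence]\label{T1}
For every $\Lambda>0$ there are $\Gamma_0,C,\beta>0$ such that, whenever $\Gamma_0\eps\le\bar n\le\Lambda$, problem \eqref{BE}--\eqref{inert} has a solution with $F_i\le Ce^{-\beta E_i}$ for all $i$.
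\end{theorem}

Any sequence of these solutions is admissible.

\begin{theorem}[Maxwell--Stefan limit]\label{T2}
Consider an admissible sequence with $\eps\to0$ and $\bar n\to\bar n_\infty\in(0,\infty)$. Along a subsequence, $J_i/\eps\to j_i$, $J_E/\eps\to j_E$, the pressure tends to a limit $P$, and
\[
\sup_{0\le x\le1}\big\|\F(x)-\M[P,\bc(x),T(x)]\big\|_{L^1_6}\to0 .
\]
The pair $(\bc,T)$ is a smooth positive solution of \eqref{MS1}--\eqref{MS2} on $[0,1]$, with
\begin{equation}\label{BVP}
Pc_i(a)=p_i^a\ \ (i<N),\qquad T(a)=T_a,\qquad j_N=0,\qquad\int_0^1\frac{Pc_N}T\dd x=\bar n_\infty .
\end{equation}
\end{theorem}

For a vanishing amount of inert gas, the limit is unique. Assume that $P^0>P^1$. The \emph{layer} $(\bc^*,T^*)(y)$, $y\le0$, is the solution of \eqref{MS1}--\eqref{MS2} with the fluxes and final values
\begin{equation}\label{layer}
j_i=\frac{p_i^0}{P^0},\quad c_i^*(0)=\frac{p_i^1}{P^0}\quad(i<N),\qquad j_N=0,\qquad j_E=\frac52T_0,\qquad T^*(0)=T_1 .
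\end{equation}

\begin{theorem}[Trace of inert gas]\label{T3}
Let $P^0>P^1$. The layer exists on $(-\infty,0]$, is unique, and
\[
\sG:=\int_{-\infty}^0\frac{P^0c_N^*}{T^*}\dd y\in(0,\infty).
\]
For every admissible sequence with $\bar n\to0$ and $\Gamma=\bar n/\eps\to\infty$, we have
\[
\Gamma J_i\to\sG\,\frac{p_i^0}{P^0}\quad(i<N),\qquad\Gamma J_E\to\frac52\,\sG\,T_0,\qquad P\to P^0,
\]
\[
\sup_{0\le x\le1}\Big\|\F(x)-\M[P^0,\bc^*,T^*]\Big(\sG\,\frac{x-1}{\bar n}\Big)\Big\|_{L^1_6}\to0 .
\]
\end{theorem}

\begin{cor}[Ghost effect]\label{C}
Let $P^0>P^1$ and $A,\eta>0$. There is $\Gamma_1$ such that the following holds for each fixed $\Gamma\ge\Gamma_1$. Every sequence of solutions with values in $\cK_A$, $\eps\to0$ and $\bar n=\Gamma\eps$ has a subsequence that converges in $L^1((0,1)\times\R^3)$ to a Maxwellian independent of $x$. This Maxwellian contains no inert gas, and its velocity $(u,0,0)$ satisfies
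\[
\big|\Gamma u-\sG\,T_0/P^0\big|\le\eta .
\]
\end{cor}

Thus the choices $\bar n=\Gamma\eps$ and $\bar n=2\Gamma\eps$ both leave pure vapour in the limit, but the first flow is about twice as fast as the second.

\begin{remark}\label{R}
(i) If $\gamma=0$, then $\chi_i=0$ and the $f_{ik}$ are constants. If moreover $T_0=T_1$, the limit is isothermal and \eqref{MS1} is the steady Maxwell--Stefan law of \cite{BGS,BB}. For $N=2$ one obtains Stefan's law
\[
j_1=\frac{T_0}{f_{12}}\log\frac{P-p_1^1}{P-p_1^0}=\frac{p_1^0-p_1^1}{f_{12}\,\bar n_\infty}.
\]
Appendix~\ref{AppB} proves this, together with a flux estimate in this case for all solutions and all $\Gamma$.

(ii) The results concern steady plane flows. We do not prove uniqueness for the kinetic problem or for \eqref{BVP}, nor existence for $\Gamma<\Gamma_0$.
\end{remark}

The proof starts from two opposite inequalities. The $H$-theorem bounds the entropy production by $C\eps\varphi$. Friction against the stagnant gas bounds it from below by a multiple of $\bar n\varphi^2$. Hence $\varphi\le C/\Gamma$, however large the data are. A coercivity estimate that is uniform in the composition then gives compactness up to the walls and identifies the limit. Finally, the limit profiles obey bounds that do not depend on $A$. This closes a continuation argument for existence.

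\section{Diffusion limit and existence theory}\label{S3}

\subsection{Structural properties}
We measure the entropy production by
\[
\cD(\F)=\sum_{i,k}\int\Big(\sqrt{F_i'F_{k*}'}-\sqrt{F_iF_{k*}}\Big)^2\dd\omega_{ik}.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{QD}
\|\Q(\F,\F)\|_{L^1}\le C\sqrt{\cD(\F)}\qquad\text{on }\cK_A .
\end{equation}

\begin{lemma}[Gain term]\label{Lgain}
(i) As $\F$ ranges over $\cK_A$, the functions $Q_i^+(\F,\F)$ form a relatively compact set in $L^1$, and the functions $\nu_i[\F]/\jv^\gamma$ form a relatively compact set in $L^\infty$.

(ii) Let $\beta,A_1>0$ and $W_i=\jv^{-1}e^{-\beta E_i}$. On the set $\{0\le F_i\le A_1W_i\}$, the maps $\F\mapsto Q_i^+(\F,\F)/(\jv^\gamma W_i)$ and $\F\mapsto\nu_i[\F]/\jv^\gamma$ are uniformly continuous from $L^1$ to $L^\infty$.
\end{lemma}

For a Maxwellian $\M$, define
\begin{gather*}
\Delta_{ik}\bh=\sqrt{M_i'}\,h_{k*}'+\sqrt{M_{k*}'}\,h_i'-\sqrt{M_i}\,h_{k*}-\sqrt{M_{k*}}\,h_i,\\
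(\bL_\M\bh)_i=-\sum_k\int B_{ik}\sqrt{M_{k*}}\,\Delta_{ik}\bh\dd v_*\dd\sigma .
\end{gather*}
This is the symmetric linearized operator, and $\langle\bL_\M\bh,\bh\rangle=\frac14\sum_{i,k}\int(\Delta_{ik}\bh)^2\dd\omega_{ik}$. The definition makes sense when some densities vanish. We need this case, because the inert gas is nearly absent from most of the slab in Theorem~\ref{T3}.

\begin{lemma}[Uniform spectral gap]\label{Lgap}
The kernel of $\bL_\M$ is the $(N+4)$-dimensional space
\[
Z_\M=\Big\{\Big(\sqrt{\cM_i^T(v-u)}\,\big(\alpha_i+\sqrt{n_i}\,(m_i\,b\cdot v+d\,E_i)\big)\Big)_i:\ \alpha\in\R^N,\ b\in\R^3,\ d\in\R\Big\}.
\]
One has $\operatorname{dist}_\cH(\bh,Z_\M)^2\le C\langle\bL_\M\bh,\bh\rangle$. The constant is uniform when $\sum_in_i$ and $T$ stay in compact subsets of $(0,\infty)$ and $u$ is bounded.
\end{lemma}

Let $\M_\F$ be the Maxwellian at rest that has the same densities and total energy as $\F$.

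\begin{lemma}[Nonlinear coercivity]\label{Lcoer}
Restrict $\F\in\cK_A$ by $\sum_in_i\ge1/A$. Any sequence of such $\F$ with $\cD(\F)\to0$ is relatively compact in $L^1_6$, and its limit points are Maxwellians. Moreover the temperature of $\M_\F$ lies in $[1/C,C]$, and
\[
\big\|\sqrt\F-\sqrt{\M_\F}\big\|_\cH\le C\Big(\sqrt{\cD(\F)}+\Big|\sum_i\int v_1F_i\dd v\Big|\Big),\qquad C=C(A).
\]
\end{lemma}

We now turn to the limit system. Write $\tau=T^{1-\gamma/2}$ and
\[
w_i=j_i-c_ij,\qquad q=\frac{j_E}T-\frac52j,\qquad\sD=-\sum_{c_i>0}j_i\frac{c_i'}{c_i}-q\,\frac{T'}T .
\]
The coefficients $f_{ik},\chi_i,\kappa$ are continuous on the closed simplex and smooth in its interior.

\begin{lemma}[Constitutive relations]\label{Lconst}
Let $\M=\M[P,\bc,T]$ and $\bg\in\cH$, and let $c_i',T'$ be real numbers with $\sum_ic_i'=0$. Suppose that $g_i=0$ and $c_i'=0$ when $c_i=0$, and that
\[
v_1\sqrt{M_i}\,\Big(\frac{c_i'}{c_i}+\Big(\frac{E_i}T-\frac52\Big)\frac{T'}T\Big)=-(\bL_\M\bg)_i\qquad\text{when }c_i>0 .
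\]
Then $j_i=\int v_1\sqrt{M_i}\,g_i\dd v$ and $j_E=\sum_i\int v_1E_i\sqrt{M_i}\,g_i\dd v$ satisfy \eqref{MS1}--\eqref{MS2}, and $\langle\bL_\M\bg,\bg\rangle=\sD$.
\end{lemma}

A \emph{profile} is a $C^1$ solution $(\bc,T)$ of \eqref{MS1}--\eqref{MS2} on an interval, with constant fluxes, $\bc$ in the closed simplex and $T>0$.

\begin{lemma}[Profiles]\label{Lprof}
(i) A profile satisfies
\begin{equation}\label{ci}
c_i'=-\frac{\sR_{ii}}\tau\,j_i+d_ic_i,\qquad d_i=\frac1\tau\sum_{k\ne i}f_{ik}j_k-\chi_i\frac{T'}T,\qquad\frac{1-c_i}C\le\sR_{ii}(\bc)\le C .
\end{equation}
Either $c_i>0$ in the interior of the interval, or $c_i\equiv0$ and $j_i=0$.

(ii) The function $S=\sum_{j_i\ne0}j_i\log c_i-\frac52j\log T-j_E/T$ satisfies $S'=-\sD$. With $\mathsf y=\sum_i|w_i|+|q|$, one has $\mathsf y^2\le C\tau\sD$ and $\mathsf y\,|T'|/T\le C\sD$.
\end{lemma}

We say that a profile \emph{connects the walls} with pressure $P$ if $j_N=0$ and if $(Pc_1,\dots,Pc_{N-1},T)$ tends to the data of wall $0$ at the left end and to those of wall $1$ at the right end. The ends may be infinite. By Lemma~\ref{Lprof}, such a profile satisfies
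\begin{equation}\label{Sdef}
\int\sD=\cS(j_\cdot):=\sum_{i<N}j_i\log\frac{p_i^0}{p_i^1}-\frac52j\log\frac{T_0}{T_1}+j_E\Big(\frac1{T_1}-\frac1{T_0}\Big).
\end{equation}

\begin{lemma}[A priori bounds]\label{Lbounds}
Let the wall data range over a compact set, and let $\Lambda>0$. There are constants $T_\pm,P_+>0$ such that every profile connecting the walls satisfies $T_-\le T\le T_+$. If its interval is $[0,1]$ and $\int_0^1Pc_N/T\dd x\le\Lambda$, then also $P\le P_+$.
\end{lemma}

\subsection{Proof of Theorems \ref{T2} and \ref{T3}}
In Steps 1 to 4 we consider an admissible sequence with $\bar n\le\Lambda$ and $\Gamma\ge1$. With the existence proof in mind, we let the wall data vary along the sequence and converge to positive limits.

The incoming particles at $x=0$ give $P\ge P^0/2$. H\"older's inequality gives $P\le CA^{2/7}(\sum_in_i)^{5/7}$. After increasing $A$, we thus have $\sum_in_i\ge1/A$ at every point, and Lemma~\ref{Lcoer} applies.

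\step{Step 1 -- The entropy inequality.}
Let $\M^a$ be the vector of Maxwellians in \eqref{BC}, and put
\[
\mathcal B_a=\sum_i\int|v_1|\Big(F_i\log\frac{F_i}{M_i^a}-F_i+M_i^a\Big)(a,v)\dd v\ge0 .
\]
Only the velocities that hit the wall contribute. If $p_N^a=0$, then $F_N(a,\cdot)=0$ by \eqref{inert}, and we omit that term. Every solution satisfies
\begin{equation}\label{entropy}
\frac1\eps\int_0^1\cD(\F)\dd x+\mathcal B_0+\mathcal B_1\le\cS(J_\cdot)\le C\varphi .
\end{equation}
To see this, multiply \eqref{BE} by $\log(F_i+\eta e^{-E_i})$, symmetrize, and use $(s-t)\log(s/t)\ge4(\sqrt s-\sqrt t)^2$. By the Gaussian bound, replacing $\F$ with $(F_i+\eta e^{-E_i})_i$ in the collision integral costs $O(\eta|\log\eta|)$. Letting $\eta\to0$ gives
\[
\frac1\eps\int_0^1\cD\dd x\le H(0)-H(1),\qquad H=\sum_i\int v_1(F_i\log F_i-F_i)\dd v .
\]
Now $H(0)=-\mathcal B_0+\sum_i\int v_1F_i\log M_i^0$ and $H(1)=\mathcal B_1+\sum_i\int v_1F_i\log M_i^1$. The difference of the two sums is $\cS(J_\cdot)$. The unknowns $p_N^a$ drop out because $J_N=0$.

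\step{Step 2 -- The inert gas bounds the fluxes.}

\begin{prop}\label{Pflux}
There is a constant $C$ such that $\varphi\le C/\Gamma$ and, for every interval $I\subset[0,1]$ and every $i<N$,
\begin{equation}\label{friction}
|J_i|\int_In_N\dd x\le C\Big(\bar n\int_I\cD\dd x\Big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
The function $\zeta=|z|^{-\gamma}(z_1-|z|\sigma_1)$ changes sign under the exchange of pre- and post-collisional variables. It satisfies $\int B_{iN}\zeta\dd\sigma=\lambda_{iN}z_1$ and $\int B_{iN}\zeta^2\dd\sigma\le C\jv^2\langle v_*\rangle^2$. Since $J_N=0$,
\[
\lambda_{iN}\,n_NJ_i=\int F_iF_{N*}\,\zeta\dd\omega_{iN}=\frac12\int\big(F_iF_{N*}-F_i'F_{N*}'\big)\zeta\dd\omega_{iN}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{fr0}
n_N|J_i|\le C\sqrt\cD\,\Big(\int\jv^2F_N\dd v\Big)^{1/2}.
\end{equation}

Next we claim that, at each $x$,
\begin{equation}\label{cool}
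\int E_NQ_N(\F,\F)\dd v\le Cn_N-\frac1C\int\jv^2F_N\dd v .
\end{equation}
If $n_N\ge1/(2A)$, this holds because all the terms are bounded. Otherwise the vapours have total density at least $1/(2A)$. Collisions between inert particles conserve their energy. For $k<N$, with $V=(m_Nv+m_kv_*)/(m_N+m_k)$,
\[
\int E_NQ_{Nk}\dd v=-\frac{\lambda_{Nk}m_Nm_k}{m_N+m_k}\iint|z|^\gamma\,(V\cdot z)\,F_NF_{k*}\dd v_*\dd v .
\]
We have $V\cdot z\ge C^{-1}|v|^2-C|v_*|^2$. Uniform integrability and the moment bound give
\[
\sum_{k<N}\int|z|^\gamma F_{k*}\dd v_*\ge C^{-1}\jv^\gamma,\qquad\sum_{k<N}\int|z|^\gamma|v_*|^2F_{k*}\dd v_*\le C\jv^\gamma .
\]
So the left side of \eqref{cool} is at most $\int F_N\jv^\gamma(C-C^{-1}|v|^2)\dd v$, and the claim follows.

The left side of \eqref{cool} equals $\eps\partial_x\int v_1E_NF_N\dd v$. Integrating in $x$, we find
\[
\int_0^1\!\!\int\jv^2F_N\dd v\dd x\le C(\bar n+\eps)\le C\bar n .
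\]
Together with \eqref{fr0}, this gives \eqref{friction}. Taking $I=[0,1]$ yields $J_i^2\le C\bar n^{-1}\int_0^1\cD$.

Since $\M_\F$ carries no energy flux, Lemma~\ref{Lcoer} and the bound on the sixth moment give $|J_E|\le C(\sqrt\cD+|J|)$ at each point. As $\bar n\le\Lambda$, we conclude from \eqref{entropy} that
\[
\varphi^2\le\frac C{\bar n}\int_0^1\cD\dd x\le\frac{C\eps\varphi}{\bar n}.\qedhere
\]
\end{proof}

\step{Step 3 -- Local limits.}
From now on $\Gamma\to\infty$, so that $\eps\to0$ and $\varphi\to0$. Choose $\delta\to0$ with $\delta\ge\eps$ and $\varphi\le C\delta$. After extraction, $J_i/\delta\to j_i$, $J_E/\delta\to j_E$, and the pressure has a limit, still written $P$. In the variable $y=\delta x/\eps\in[0,\ell]$, where $\ell=\delta/\eps$, we have
\begin{equation}\label{resc}
\delta\,v_1\partial_y\F=\Q(\F,\F),\qquad\limsup\ \delta^{-2}\int_0^\ell\cD\dd y\le\cS(j_\cdot).
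\end{equation}

\begin{prop}\label{Ploc}
Let $I$ be a closed interval, and let $y_0$ be a sequence such that, for each compact interval $K\subset I$, eventually $y_0+K\subset[0,\ell]$. Along a subsequence, $\F(y_0+\cdot)\to\M[P,\bc,T]$ in $L^1_6$, locally uniformly on $I$. Here $(\bc,T)$ is a profile with fluxes $j_i,j_E$ and $1/C\le T\le C$, and
\begin{equation}\label{lsc}
\int_K\sD\dd y\le\liminf\ \delta^{-2}\int_{y_0+K}\cD\dd y .
\end{equation}
At an endpoint of $I$ that corresponds to the wall $a$, one has $T=T_a$ and $Pc_i=\lim p_i^a$ for all $i\le N$.
\end{prop}

\begin{proof}
We translate by $y_0$. By \eqref{QD} and \eqref{resc},
\[
\|v_1(\F(y)-\F(\tilde y))\|_{L^1}\le C|y-\tilde y|^{1/2}.
\]
The mass of $\{|v_1|<\eta\}$ is small uniformly on $\cK_A$. Hence $\F$ is equicontinuous in $y$ with values in $L^1_6$, and so are the parameters of $\M_\F$. After extraction, these parameters converge locally uniformly. Call $\M$ the limiting Maxwellian at rest.

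By Lemma~\ref{Lcoer}, the fluctuation
\[
\bg^\delta=\frac2\delta\big(\sqrt\F-\sqrt{\M_\F}\big)
\]
is bounded in $L^2(K;\cH)$ for every $K$. We may assume that it converges weakly to some $\bg$. This bound and equicontinuity imply that $\F\to\M$ locally uniformly in $L^1_6$. In particular $\jv^3\sqrt\F\to\jv^3\sqrt\M$ locally uniformly in $L^2_v$. Conservation of momentum shows that $\M=\M[P,\bc,T]$ with $P$ constant. At a wall, $\M$ agrees with the limit of the data \eqref{BC} on a half-space of velocities. Since $p_1^a>0$, this gives the stated boundary values.

With $\Delta_{ik}$ taken at $\M_\F$, we have
\begin{equation}\label{qd}
\frac1\delta\Big(\sqrt{F_i'F_{k*}'}-\sqrt{F_iF_{k*}}\Big)=\frac12\Delta_{ik}\bg^\delta+\frac\delta4\big(g_i^{\delta\prime}g_{k*}^{\delta\prime}-g_i^\delta g_{k*}^\delta\big).
\end{equation}
The last term tends to $0$ in $L^2(\mathrm dy\,\mathrm d\omega_{ik})$, because $\sup_K\|\delta\bg^\delta\|_\cH\to0$. So \eqref{qd} converges weakly in that space to $\frac12\Delta_{ik}\bg$, now taken at $\M$. By lower semicontinuity,
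\begin{equation}\label{lsc0}
\int_K\langle\bL_\M\bg,\bg\rangle\dd y\le\liminf\ \delta^{-2}\int_K\cD\dd y .
\end{equation}
The sum $\sqrt{F_i'F_{k*}'}+\sqrt{F_iF_{k*}}$ converges strongly to $2\sqrt{M_iM_{k*}}$ in the same space. Multiplying it by \eqref{qd}, we can pass to the limit in the equation:
\begin{equation}\label{limeq}
v_1\partial_yM_i=-\sqrt{M_i}\,(\bL_\M\bg)_i\qquad\text{in distributions}.
\end{equation}
Similarly, the identity $F_i-M_{\F,i}=\frac\delta2g_i^\delta(\sqrt{F_i}+\sqrt{M_{\F,i}})$ gives, for a.e.\ $y$,
\[
j_i=\int v_1\sqrt{M_i}\,g_i\dd v,\qquad j_E=\sum_i\int v_1E_i\sqrt{M_i}\,g_i\dd v .
\]

Testing \eqref{limeq} with $v_1$ and $v_1E_i$ shows that $c_i$ and $T\sum_ic_i/m_i$ belong to $H^1_{\rm loc}$. Hence so does $T$, and \eqref{limeq} holds for a.e.\ $y$. On the set $\{c_i=0\}$ we have $c_i'=0$ a.e., and we replace $g_i$ by $0$ there. This changes neither \eqref{limeq} nor the fluxes, and it does not increase $\langle\bL_\M\bg,\bg\rangle$. Lemma~\ref{Lconst} now gives \eqref{MS1}--\eqref{MS2} almost everywhere, so $(\bc,T)$ is $C^1$. It also turns \eqref{lsc0} into \eqref{lsc}.
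\end{proof}

\step{Step 4 -- Global structure.}

\begin{prop}\label{Pglob}
Along a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] $\varphi/\eps$ is bounded. The fluxes divided by $\eps$ converge, and $\F\to\M[P,\bc,T]$ in $L^1_6$ uniformly on $[0,1]$. The limit is a profile with the limiting fluxes, and it satisfies \eqref{BVP} with $\bar n_\infty=\lim\bar n\ge0$.
\item[(b)] $\varphi/\eps\to\infty$. Up to the reflection $(x,v_1)\mapsto(1-x,-v_1)$, the pressure tends to $P^0\ge P^1$, and for some $j>0$,
\[
J_i/\varphi\to jp_i^0/P^0\quad(i<N),\qquad J_E/\varphi\to\tfrac52jT_0 .
\]
There is a profile on $(-\infty,0]$ with these fluxes that connects the walls, and
\[
\sup_x\Big\|\F(x)-\M[P^0,\bc,T]\Big(\frac{\varphi(x-1)}\eps\Big)\Big\|_{L^1_6}\to0,\qquad\Gamma\varphi\to\int_{-\infty}^0\frac{P^0c_N}T\dd y<\infty .
\]
\end{enumerate}
\end{prop}

\begin{proof}
If $\varphi/\eps$ is bounded, apply Proposition~\ref{Ploc} with $\delta=\eps$ and $I=[0,1]$. Otherwise we may assume that $\varphi/\eps\to\infty$, and we take $\delta=\varphi$. Then $\ell\to\infty$ and $\sum_i|j_i|+|j_E|=1$.

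Consider any profile given by Proposition~\ref{Ploc} on an unbounded interval. It is Lipschitz, and $\int\sD<\infty$. By Lemma~\ref{Lprof}(ii), the functions $w_i$ and $q$ are square integrable, so they tend to $0$ at each infinite end. Since the fluxes are not all zero, this forces $j\ne0$. After a reflection, $j>0$. At each infinite end, the profile therefore tends to the state
\[
c_i^\infty=j_i/j,\qquad T^\infty=2j_E/(5j).
\]
In particular $j_i\ge0$. By Gibbs' inequality, this state is the unique maximizer of
\[
S=j\Big(\sum_{c_i^\infty>0}c_i^\infty\log c_i-\frac52\log T-\frac52\frac{T^\infty}T\Big).
\]
But $S$ is nonincreasing along profiles. Hence \emph{every such profile whose interval is unbounded above is constant and equal to $(\bc^\infty,T^\infty)$}.

Apply this with $y_0=0$ and $I=[0,\infty)$. The boundary values give $T^\infty=T_0$ and $Pc_i^\infty=p_i^0$ for $i<N$. As $c_N^\infty=0$, we get $P=P^0$, and the fluxes have the stated form. Next take $y_0=\ell$ and $I=(-\infty,0]$. We obtain a profile that connects the walls, and $P^1\le P^0$ because $c_N(0)\ge0$.

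Suppose the convergence to this profile were not uniform. It would then fail along a sequence of points $y_0$ with $\ell-y_0\to\infty$. If $y_0$ is bounded, these points are covered by the constant limit at the left wall. If $y_0\to\infty$, they are covered by a limit on $I=\R$, which is also constant. In both cases $\F(y_0)$ tends to $\M[P^0,\bc^\infty,T^\infty]$ along a subsequence. So does the profile at $y_0-\ell$, which is a contradiction.

It remains to show that no inert gas is lost. We have $\int_0^\ell n_N\dd y=\Gamma\varphi\le C$. By \eqref{resc}, \eqref{lsc} and \eqref{Sdef}, for each $R>0$,
\[
\limsup\ \delta^{-2}\int_0^{\ell-R}\cD\dd y\le\cS(j_\cdot)-\int_{-R}^0\sD\dd y=\int_{-\infty}^{-R}\sD\dd y .
\]
In the variable $y$, \eqref{friction} reads
\[
|J_1|\int_0^{\ell-R}n_N\dd y\le C\Big(\Gamma\varphi\int_0^{\ell-R}\cD\dd y\Big)^{1/2}.
\]
Since $J_1/\delta\to j_1>0$, it follows that $\limsup\int_0^{\ell-R}n_N\dd y$ tends to $0$ as $R\to\infty$. This gives the limit of $\Gamma\varphi$.
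\end{proof}

\step{Step 5 -- Conclusion.}
In the setting of Theorem~\ref{T2}, Proposition~\ref{Pflux} gives $\varphi/\eps\le C/\bar n$, so case (a) holds. The vapour fractions are positive by Lemma~\ref{Lprof}(i) and the boundary values. The fraction $c_N$ solves the linear equation $c_N'=d_Nc_N$ and is not identically zero, so it is positive. The profile stays in the open simplex and is therefore smooth. This proves Theorem~\ref{T2}.

In the setting of Theorem~\ref{T3}, case (a) would give $c_N\equiv0$, hence $P^0=P=P^1$. The reflected form of case (b) would give $P^1\ge P^0$. So case (b) holds as written. The change of variable $y\mapsto jy$ turns its profile into a solution of \eqref{layer} on $(-\infty,0]$. This solution lies in the open simplex, since $c_N(0)=1-P^1/P^0>0$. It is thus unique by the Cauchy--Lipschitz theorem. Admissible sequences exist by Theorem~\ref{T1}, whose proof does not use Theorem~\ref{T3}. So the layer exists and $0<\sG<\infty$.

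We have $j\Gamma\varphi\to\sG$, which gives the limits of the fluxes. Also $j\varphi/\eps=(1+o(1))\,\sG/\bar n$. Since the layer has a limit at $-\infty$, this change of scale preserves uniform convergence. The limit does not depend on the subsequence, and Theorem~\ref{T3} follows.\qed

\begin{proof}[Proof of Corollary \ref{C}]
Theorem~\ref{T3} holds along every sequence with values in $\cK_A$. So the numbers $\Gamma J$, $\Gamma J_E$ and $P$ are as close as we wish to $\sG$, $\frac52\sG T_0$ and $P^0$, once $\Gamma$ is large and $\bar n$ is small.

Fix a large $\Gamma$ and let $\eps\to0$. After extraction, $J_i$, $J_E$ and $P$ converge, and we keep these names for the limits. By \eqref{entropy}, we may assume that $\cD(\F(x))\to0$ for a.e.\ $x$. For such $x$, Lemma~\ref{Lcoer} shows that $\F(x)$ is relatively compact, with Maxwellian limit points. Each of them has a velocity $(u,0,0)$ and satisfies
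\[
n_iu=J_i,\qquad T\sum_in_i=P-\mathcal Ju,\qquad J_E=\tfrac52Pu-2\mathcal Ju^2,\qquad\text{where }\mathcal J=\sum_im_iJ_i=O(1/\Gamma).
\]
The first relation gives $0<|u|\le C/\Gamma$ and $n_N=0$. For large $\Gamma$, the third has only one root of this size, and $\Gamma u=\frac25\Gamma J_E/P+O(\Gamma^{-2})$. The first two then determine $n_i$ and $T$. So the limit point is unique and independent of $x$. Dominated convergence ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We use the following form of the continuation principle \cite{Bro,Maw}. Let $\mathcal X$ be a nonempty closed bounded convex subset of a Banach space, and let $\Phi:[0,2]\times\mathcal X\to\mathcal X$ be continuous with relatively compact range. Then the set $\{(\theta,U):\Phi(\theta,U)=U\}$ has a connected subset that meets both $\theta=0$ and $\theta=2$.

\step{Step 1 -- A truncated problem.}
For $\theta\in[0,2]$, put $t=\min(\theta,1)$ and $s=\max(\theta-1,0)$. We keep the data of wall $0$. We replace those of wall $1$ by $(1-s)$ times the data of wall $0$ plus $s$ times the data of wall $1$.

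Lemma~\ref{Lbounds} gives constants $T_\pm$ and $P_+$ for this family. We enlarge them so that all the wall temperatures lie in $[T_-,T_+]$ and $P_+\ge\max(P^0+\Lambda T_0,P^1)$. Let $\mathcal N$ be the compact set of all $\M[P,\bc,T]$ with $P^0\le P\le P_+$ and $T_-\le T\le T_+$. Fix $\beta<1/T_+$, let $W_i$ be as in Lemma~\ref{Lgain}, and put $\bar p=2P_+$. Choose $a_0,A_0>0$ such that
\begin{equation}\label{margin}
\nu_i[\M]\ge2a_0\jv^\gamma,\qquad Q_i^+(\M,\M)=\nu_i[\M]M_i\le\tfrac12A_0\jv^\gamma W_i\qquad(\M\in\mathcal N).
\end{equation}
Then choose $A_1\ge A_0/a_0$ so that $A_1\mathbf W$ dominates all elements of $\mathcal N$ and all the data \eqref{BC} with $p_N^a\le\bar p$. None of these constants depends on $\eps$ or $\bar n$.

Let $\mathcal X$ be the set of triples $(\F,p_N^0,p_N^1)$ in $C([0,1];L^1)^N\times[0,\bar p]^2$ such that $\F$ is even in $v_2,v_3$ and $0\le F_i\le A_1W_i$. Define $\Phi(\theta,\F,p_N^0,p_N^1)=(\tilde\F,\tilde p_N^0,\tilde p_N^1)$ as follows. The function $\tilde\F$ solves
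\[
v_1\partial_x\tilde F_i=\frac t\eps\big(G_i-a_i\tilde F_i\big),\qquad a_i=\max\big(\nu_i[\F],a_0\jv^\gamma\big),\qquad G_i=\min\big(Q_i^+(\F,\F),A_0\jv^\gamma W_i\big),
\]
with the boundary values \eqref{BC}. The numbers $\tilde p_N^0$ and $\tilde p_N^1$ are the projections onto $[0,\bar p]$ of
\[
p_N^0+\bar n-\int_0^1\!\!\int F_N\dd v\dd x\qquad\text{and}\qquad\sqrt{2\pi m_NT_1}\int_{v_1>0}v_1F_N(1,v)\dd v ,
\]
where $T_1$ is the current temperature of wall $1$.

By Duhamel's formula, $\tilde F_i$ is an average of the boundary value and of values of $G_i/a_i$. So $\Phi$ maps into $\mathcal X$. It is continuous by Lemma~\ref{Lgain}(ii) and dominated convergence.

The bounds on $\tilde F_i$ and $v_1\partial_x\tilde F_i$ make $\tilde\F$ equicontinuous in $x$ with values in $L^1$. On $\{|v_1|\ge\eta,\ |v|\le1/\eta\}$, the exponential factors in Duhamel's formula are equicontinuous in $v$. The sources $G_i(x,\cdot)$ lie in a fixed compact subset of $L^1$, by Lemma~\ref{Lgain}(i). The Kolmogorov--Riesz criterion then shows that $\tilde\F(x)$ stays in a compact subset of $L^1$. By Ascoli's theorem, $\Phi$ has relatively compact range. Let $\mathcal C$ be the resulting connected set of fixed points.

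\step{Step 2 -- Regular fixed points.}
Call a fixed point \emph{regular} if
\[
\inf_{i,x,v}\frac{\nu_i[\F]}{\jv^\gamma}>a_0,\qquad\operatorname*{ess\,sup}_{i,x,v}\frac{Q_i^+(\F,\F)}{\jv^\gamma W_i}<A_0,\qquad0<p_N^0<\bar p,\qquad p_N^1<\bar p .
\]
By Lemma~\ref{Lgain}(ii), the regular points form an open subset of $\mathcal C$. At a regular point no truncation acts. Thus $\F$ satisfies $v_1\partial_x\F=(t/\eps)\Q(\F,\F)$ and \eqref{BC}, it has inert amount $\bar n$, and its inert flux vanishes at $x=1$, hence everywhere. These properties pass to limits of regular points. So it suffices to prove that every fixed point at $\theta=0$, and every fixed point with these properties, is regular. Then $\mathcal C$ consists of regular points, and $\theta=2$ gives the theorem.

\step{Step 3 -- Equal walls.}
Let $\theta=0$. A fixed point does not depend on $x$, and $p_N^1=p_N^0$. Moreover $p_N^0$ is the projection of $p_N^0+\bar n-p_N^0/T_0$, which forces $p_N^0=\bar nT_0$.

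Let $0<\theta\le1$. For a solution, $\cS=0$, so \eqref{entropy} gives $\cD=0$. Again $\F$ does not depend on $x$, and \eqref{inert} gives $p_N^0=p_N^1=\bar nT_0$.

In both cases $\F$ is a Maxwellian at rest with temperature $T_0$ and pressure $P^0+\bar nT_0$. It belongs to $\mathcal N$, so the point is regular by \eqref{margin}.

\step{Step 4 -- Different walls.}
Let $1\le\theta\le2$. We first show that every solution has $p_N^0>0$. Otherwise $F_N(0,\cdot)=0$, since $J_N=0$. Duhamel's formula then gives $Q_N^+=0$ for a.e.\ $x$ and a.e.\ $v$ with $v_1<0$. It also shows that $F_1>0$ a.e. Therefore
\[
\int_{v_1<0}Q_N^+\dd v\ge\int F_NF_{1*}\,\mathbf 1_{\{v_1'<0\}}\dd\omega_{N1}>0
\]
wherever $n_N>0$. So $F_N=0$, which contradicts $\bar n>0$.

We claim that the other strict inequalities hold for all solutions with $F_i\le A_1W_i$, provided that $\bar n\le\Lambda$ and $\Gamma\ge\Gamma_0$ for a suitable $\Gamma_0$. If not, there is a sequence of counterexamples with $\Gamma\to\infty$ and convergent wall data. It is admissible, so Proposition~\ref{Pglob} applies. In both of its cases the limit profile connects the walls. By Lemma~\ref{Lbounds}, the limit takes its values in $\mathcal N$. Hence, along a subsequence,
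\[
\sup_x\ \operatorname{dist}_{L^1}(\F(x),\mathcal N)\to0,\qquad\limsup p_N^a\le P_+<\bar p .
\]
By Lemma~\ref{Lgain}(ii) and \eqref{margin}, the terms of this subsequence are eventually regular. This contradiction proves the claim and Theorem~\ref{T1}.\qed

\section{Technical proofs of the structural properties}\label{S4}

\subsection{Proof of Lemma \ref{Lgain}}
(i) The functions $\nu_i[\F]/\jv^\gamma$ are bounded and equicontinuous on $\R^3\cup\{\infty\}$, so Ascoli's theorem applies to them.

The map $Q_{ik}^+$ is bilinear and bounded from $L^1_1\times L^1_1$ to $L^1$. Elements of $\cK_A$ are uniformly approximated in $L^1_1$ by their truncations to $\{F_i\le R,\ |v|\le R\}$. It is thus enough to consider functions $f,g$ that are bounded by $R$ and supported in $\{|v|\le R\}$. For these, $Q_{ik}^+(f,g)$ is supported in a fixed ball, and its Fourier transform at $\xi$ is
\[
\int_{|z|\le2R}\widehat{f\,g(\cdot-z)}(\xi)\;\Big(\int_{\mathbb S^2}B_{ik}\exp\Big(\frac{\mathrm i\,m_k\,\xi\cdot(z-|z|\sigma)}{m_i+m_k}\Big)\dd\sigma\Big)\dd z .
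\]
The first factor is bounded in $L^2_\xi$. The second is bounded, and for $z\ne0$ it tends to $0$ as $|\xi|\to\infty$, being the Fourier transform of a continuous density on a sphere. By Minkowski's inequality and dominated convergence, the $L^2$ norm over $\{|\xi|>\rho\}$ tends to $0$ as $\rho\to\infty$, uniformly in $f$ and $g$. This gives compactness in $L^2$, hence in $L^1$.

(ii) The statement on $\nu_i$ is immediate. By conservation of energy,
\[
\frac{Q_{ik}^+(W_i,W_k)}{\jv^\gamma W_i}\le C\int\langle v_*\rangle\,e^{-\beta E_k(v_*)}\,\frac{\jv}{\langle v'\rangle\langle v_*'\rangle}\dd\sigma\dd v_*,
\]
and the last fraction is bounded. Take $v=|v|e$ with $e$ a fixed unit vector, which is allowed by rotation invariance. As $|v|\to\infty$, the vectors $v'/|v|$ and $v_*'/|v|$ tend to $(m_ie+m_k\sigma)/(m_i+m_k)$ and $m_i(e-\sigma)/(m_i+m_k)$. Both limits are nonzero for a.e.\ $\sigma$. So the integral tends to $0$, and large $v$ contribute little, uniformly in $\F$.

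It remains to show that $Q_{ik}^+(f,W_k)$ and $Q_{ik}^+(W_i,f)$ are small, locally uniformly in $v$, when $f$ has a fixed Gaussian bound and is small in $L^1$. The region $|z|>R$ contributes little for large $R$. The increments $v'-v$ and $v_*'-v$ depend only on $(z,\sigma)$. Their Jacobians in $z$ are nonzero multiples of $1-\sigma\cdot z/|z|$ and $m_k+m_i\,\sigma\cdot z/|z|$, which vanish only on null sets. So each increment maps $\mathbf 1_{\{|z|\le R\}}\mathrm dz\,\mathrm d\sigma$ to a density $\rho\in L^1(\R^3)$. The remaining region thus contributes at most
\[
C\int|f(v+h)|\rho(h)\dd h\le CL\|f\|_{L^1}+C\|f\|_{L^\infty}\int_{\{\rho>L\}}\rho\qquad\text{for every }L>0 .
\]
This proves (ii).\qed

\subsection{Proof of Lemma \ref{Lgap}}
By translation and scaling, we may assume that $u=0$, $T=1$ and $\sum_in_i=1$. Then $\sqrt{M_i}=r_is_i$, with $s_i=(\cM_i^1)^{1/2}$ and $\br$ a unit vector of $\R^N$. We allow the $r_i$ to have either sign, and we write $\bL_\br$ and $Z_\br$.

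Clearly $Z_\br\subset\ker\bL_\br$. Conversely, let $\bL_\br\bh=0$, and choose $k$ with $r_k\ne0$. Since $\Delta_{kk}\bh=0$, the function $h_k/s_k$ is a collision invariant. Subtracting an element of $Z_\br$, we may assume that $h_k=0$. Then $\Delta_{ik}\bh=0$ says that $h_i/s_i$ takes the same value at $v$ and $v'$, almost everywhere. The increment $v'-v$ has a density, so $h_i/s_i$ has a set of periods of positive measure. It is therefore constant, and $\bh\in Z_\br$.

Write $\bL_\br=\nu_\br-\mathbf K_\br$, where $\nu_\br$ is multiplication by the collision frequencies. These are comparable to $\jv^\gamma$, uniformly in $\br$. We use one known fact: when all the $r_i$ are positive, $\mathbf K_\br$ is compact on $L^2(\R^3)^N$ \cite{BGPS}, \cite[Theorem 3]{Ber}. Now $\mathbf K_\br$ is a homogeneous quadratic polynomial in $\br$. Its coefficients are bounded from $\cH$ to its dual $\cH'$, by the Cauchy--Schwarz inequality. Hence $\mathbf K_\br:\cH\to\cH'$ is compact for every $\br$.

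If the estimate failed, there would be sequences $\br\to\br_\infty$ and $\bh\rightharpoonup\bh_\infty$ with $\|\bh\|_\cH=1$, $\bh$ orthogonal to $Z_\br$ in $\cH$, and $\langle\bL_\br\bh,\bh\rangle\to0$. The space $Z_\br$ depends continuously on $\br$. So $\bh_\infty$ both belongs to $Z_{\br_\infty}$ and is orthogonal to it, and $\bh_\infty=0$. By compactness $\langle\mathbf K_\br\bh,\bh\rangle\to0$. Then $\langle\nu_\br\bh,\bh\rangle\to0$, which is absurd.\qed

\subsection{Proof of Lemma \ref{Lcoer}}
Uniform integrability, the moment bound and the lower bound on the density give $\nu_i[\F]\ge C^{-1}\jv^\gamma$. They also bound the temperature of $\M_\F$ from above and below.

Suppose that $\cD(\F)\to0$. By \eqref{QD} and Lemma~\ref{Lgain}(i), the sequence $F_i=(Q_i^+-Q_i)/\nu_i[\F]$ is relatively compact in $L^1$, hence in $L^1_6$. By Fatou's lemma, its limit points belong to $\cK_A$ and satisfy $\cD=0$. The equality case of the $H$-theorem \cite{Vil,DMS} shows that their nonzero components are Gaussians with a common velocity and temperature. This proves the first assertion.

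Put $\mathbf G(\boldsymbol\rho,u,T)=(\rho_i\sqrt{\cM_i^T(v-u)})_i$ for $\boldsymbol\rho\in\R^N\setminus\{0\}$. This map is smooth and injective into $\cH$. The Maxwellians in $\cK_A$ with total density at least $1/A$ correspond to a compact set of parameters. Let $\mathcal P$ be a compact neighbourhood of that set, invariant under sign changes of the $\rho_i$. For each $\F$, minimize $\|\sqrt\F-\mathbf G\|_\cH$ over $\mathcal P$. Since $\sqrt\F\ge0$, there is a minimizer with all $\rho_i\ge0$. Write it as $\sqrt\M$, and let $\bh=\sqrt\F-\sqrt\M$.

We claim that $\|\bh\|_\cH\le C\sqrt{\cD(\F)}$. Otherwise the ratio tends to infinity along a sequence. As $\bh$ is bounded, $\cD\to0$. By the first assertion, $\bh\to0$ and the minimizers are eventually interior to $\mathcal P$. Then $\bh$ is orthogonal in $\cH$ to the range of the differential of $\mathbf G$, which is $Z_\M$. We have
\[
\sqrt{F_i'F_{k*}'}-\sqrt{F_iF_{k*}}=\Delta_{ik}\bh+h_i'h_{k*}'-h_ih_{k*},\qquad\int(h_ih_{k*})^2\dd\omega_{ik}\le C\|\bh\|_\cH^4 .
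\]
Lemma~\ref{Lgap} then gives $\sqrt\cD\ge C^{-1}\|\bh\|_\cH-C\|\bh\|_\cH^2$. This contradiction proves the claim.

The moments of $\F$ and $\M$ of order at most two differ by $O(\|\bh\|_\cH)$. Since $\F$ is even in $v_2$ and $v_3$, the velocity of $\M$ satisfies
\[
|u|\le C\Big(\|\bh\|_\cH+\Big|\sum_i\int v_1F_i\dd v\Big|\Big).
\]
The temperatures of $\M$ and $\M_\F$ differ by $O(\|\bh\|_\cH+|u|)$. Finally $|\rho_i-\sqrt{n_i}|\le\|h_i\|_{L^2}$, by the triangle inequality. As $\mathbf G$ is locally Lipschitz, the lemma follows.\qed

\subsection{Proof of Lemma \ref{Lbounds}}
Let $\jmath=\sum_i|j_i|$ and $\phi=\jmath+|j_E|$. Put $K=\frac52+\max_{i,\bc}|\chi_i(\bc)|$. We use three facts.
\begin{enumerate}
\item[(A)] By \eqref{Sdef}, $\int\sD\le C\phi$.
\item[(B)] By \eqref{MS2}, $T'$ has the strict sign of $-j_E$ wherever $|j_E|>KT\jmath$.
\item[(C)] Wherever $|j_E|\le T\jmath$, one has $\jmath\,|T'|/T\le C\sD$.
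\end{enumerate}
To check (C), note that $\jmath\le\sum_i|w_i|+|j|$ and $|j|\le\frac25(|q|+\jmath)$. So $\jmath\le C\mathsf y$, and Lemma~\ref{Lprof}(ii) applies.

\step{Step 1 -- Temperature.}
Let $\overline T=\max(T_0,T_1)$ and $\underline T=\min(T_0,T_1)$. If $\sup T>\overline T$, then $T$ crosses every level slightly above $\overline T$ in both directions. By (B), $|j_E|\le K\overline T\jmath$. Hence $0<\phi\le C\jmath$, and (C) applies where $T\ge K\overline T$. With (A) this gives
\[
\log\frac{\sup T}{K\overline T}\le\frac C\jmath\int\sD\le C .
\]
If $T_m=\inf T<\underline T$, this infimum is attained at an interior point, where $T'=0$. By (B), $|j_E|\le KT_m\jmath$. Again $0<\phi\le C\jmath$, and (C) applies where $T\ge KT_m$. Hence $\log(\underline T/(KT_m))\le C$. This gives $T_\pm$.

\step{Step 2 -- Pressure.}
Now the interval is $[0,1]$. By Step 1 and \eqref{MS2}, the coefficients in \eqref{ci} satisfy $|d_i|\le C\phi$. For $i<N$, Gr\"onwall's lemma gives
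\begin{equation}\label{gron}
c_i(x)\le\frac{p_i^0}Pe^{C\phi x}\quad\text{if }j_i\ge0,\qquad c_i(x)\le\frac{p_i^1}Pe^{C\phi(1-x)}\quad\text{if }j_i\le0 .
\end{equation}
We claim that $\phi\le C$ when $P$ is large. Assume that $\phi\ge1$. If $j_i>0$, then $c_i\le C/P\le\frac12$ on $[0,1/\phi]$, and $\sR_{ii}\ge1/C$ there. Integrating \eqref{ci} gives
\[
0\le c_i(1/\phi)\le\frac CP-\frac{j_i}{C\phi}.
\]
If $j_i<0$, we argue in the same way from $x=1$. Thus $\jmath\le C\phi/P$. For large $P$, \eqref{MS2} now shows that $|T'|\ge\phi/C$ on all of $[0,1]$. Since $T$ is bounded, the claim follows.

By \eqref{gron}, $c_i\le C/P$ for all $i<N$. So $c_N\ge\frac12$ when $P$ is large, and then $\Lambda\ge P/(2T_+)$. This bounds $P$.\qed

\appendix

\section{The transport coefficients}\label{AppA}

\subsection{Definition}
We keep the notation $\br$, $s_i$, $\bL_\br$, $Z_\br$ from the proof of Lemma~\ref{Lgap}. For $X=(\mathbf X,X_0)\in\R^N\times\R$, put
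\[
\xi_i(X)=v_1s_i\Big(X_i+r_i\big(E_i-\tfrac52\big)X_0\Big).
\]
The map $\boldsymbol\xi$ is injective. Computing Gaussian moments shows that $\boldsymbol\xi(X)$ is orthogonal to $Z_\br$ in $L^2$ if and only if $\br\cdot\mathbf X=0$. Let $\pi$ be the orthogonal projection onto this hyperplane, and let $\Pi_\br$ be the $L^2$ projection onto $Z_\br$. By Lemma~\ref{Lgap}, $\bL_\br+\Pi_\br$ is an isomorphism from $\cH$ to $\cH'$, and it depends smoothly on $\br$. Define a symmetric matrix $\mathbb A(\br)$ by
\[
\mathbb AX\cdot\tilde X=\big\langle(\bL_\br+\Pi_\br)^{-1}\boldsymbol\xi(\pi X),\,\boldsymbol\xi(\pi\tilde X)\big\rangle,\qquad\mathbb A=\begin{pmatrix}\mathsf A&\mathbf a\\\mathbf a^{\mathsf T}&\alpha\end{pmatrix}.
\]
It is smooth on the unit sphere. It vanishes on $(\br,0)$ and is uniformly positive definite on $(\br,0)^\perp$. Let $\sR$ be the inverse of $\mathsf A$ on $\br^\perp$, extended by $\sR\br=0$. Set $\mathbf k=\sR\mathbf a$ and $\kappa=\alpha-\mathbf a\cdot\sR\mathbf a>0$.

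For a diagonal matrix $\mathsf O$ with entries $\pm1$, we have $\bL_{\mathsf O\br}=\mathsf O\bL_\br\mathsf O$. It follows that $\sR(\mathsf O\br)=\mathsf O\sR(\br)\mathsf O$, $\mathbf k(\mathsf O\br)=\mathsf O\mathbf k(\br)$ and $\kappa(\mathsf O\br)=\kappa(\br)$. A smooth function that is odd in $r_i$ is divisible by $r_i$. We may therefore define
\[
\sR_{il}=-r_ir_lf_{il}\quad(i\ne l),\qquad k_i=r_i\chi_i .
\]
The functions $f_{il}$, $\chi_i$ and $\kappa$ are smooth on the sphere and even in each variable. They are thus functions of $c_i=r_i^2$, continuous on the closed simplex and smooth inside it. From $\sR\br=0$ and $\mathbf k\cdot\br=0$ we get
\begin{equation}\label{Rii}
\sR_{ii}=\sum_{l\ne i}f_{il}c_l,\qquad\sum_ic_i\chi_i=0,\qquad\frac{1-c_i}C\le\sR_{ii}\le C .
\end{equation}
The last bounds hold because $\sR$ is uniformly positive definite on $\br^\perp$.

\subsection{An equivalent form of the system}
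Let $r_i=\sqrt{c_i}$, and suppose that $c_i'=j_i=0$ whenever $c_i=0$. Define
\[
X_i=\frac{c_i'}{r_i},\qquad Y_i=\frac{w_i}{r_i},\qquad X_0=\frac{T'}T,\qquad Y_0=q,
\]
with $X_i=Y_i=0$ when $r_i=0$. Both $\mathbf X$ and $\mathbf Y$ are orthogonal to $\br$, and $\sD=-X\cdot Y$. By block elimination, the relation
\begin{equation}\label{Ons}
Y=-\tau\,\mathbb AX
\end{equation}
is equivalent to
\[
\tau(\mathbf X+\mathbf kX_0)=-\sR\mathbf Y,\qquad q=\mathbf k\cdot\mathbf Y-\tau\kappa X_0 .
\]
By \eqref{Rii}, $r_i(\sR\mathbf Y)_i=\sum_{l\ne i}f_{il}(c_lj_i-c_ij_l)$ and $\mathbf k\cdot\mathbf Y=\sum_i\chi_ij_i$. When $r_i=0$, the $i$-th equation reads $0=0$. So \eqref{Ons} is equivalent to \eqref{MS1}--\eqref{MS2}.

\subsection{Proof of Lemma \ref{Lconst}}
Put $\boldsymbol\psi(v)=\sqrt P\,T^{3/4}\bg(\sqrt T\,v)$. Under the unitary dilation by $\sqrt T$, the operator $\bL_\M$ becomes $PT^{\gamma/2-1}\bL_\br$. The assumptions therefore read
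\[
\bL_\br\boldsymbol\psi=-\tau\,\boldsymbol\xi(X),\qquad j_i=r_i\langle v_1s_i,\psi_i\rangle,\qquad q=\langle\boldsymbol\xi(\mathbf 0,1),\boldsymbol\psi\rangle .
\]
When $r_i=0$, both sides of the $i$-th equation vanish, because $(\bL_\br\boldsymbol\psi)_i$ then involves only $\psi_i=0$. We have $Y_i=\langle v_1s_i,\psi_i\rangle-r_ij$. For every $\tilde X\perp(\br,0)$, it follows that
\[
Y\cdot\tilde X=\langle\boldsymbol\psi,\boldsymbol\xi(\tilde X)\rangle=-\tau\,\mathbb AX\cdot\tilde X .
\]
This is \eqref{Ons}. Moreover $\langle\bL_\M\bg,\bg\rangle=\tau^{-1}\langle\bL_\br\boldsymbol\psi,\boldsymbol\psi\rangle=-X\cdot Y=\sD$.\qed

\subsection{Proof of Lemma \ref{Lprof}}
Equation \eqref{ci} is \eqref{MS1} combined with \eqref{Rii}. If $c_i$ vanishes at an interior point, then $c_i'=0$ there, since $c_i\ge0$. As $\sR_{ii}>0$ at that point, $j_i=0$. Then $c_i'=d_ic_i$, and $c_i\equiv0$. This proves (i).

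By (i), \eqref{Ons} holds in the interior of the interval. Direct differentiation gives $S'=-\sD$. Since $\sD=\tau\mathbb AX\cdot X$, the quantities $\sD$, $|Y|^2/\tau$ and $|X||Y|$ are comparable. Finally $\mathsf y\le C|Y|$ and $|T'|/T\le|X|$, which proves (ii).\qed

\section{Maxwellian molecules}\label{AppB}

Let $\gamma=0$ and $\mu_{ik}=\lambda_{ik}m_im_k/(m_i+m_k)$. The exchange of momentum is explicit:
\begin{equation}\label{mom}
\int m_iv_1Q_{ik}(F_i,F_k)\dd v=-\mu_{ik}\,(n_kJ_i-n_iJ_k).
\end{equation}
Pair the $i$-th component of $\bL_\br\boldsymbol\psi=-\tau\boldsymbol\xi(X)$ with $r_im_iv_1s_i$. This gives $Tc_i'=-\sum_k\mu_{ik}(c_kj_i-c_ij_k)$ for every $X\perp(\br,0)$. Hence $f_{ik}=\mu_{ik}$ and $\chi_i=0$. Integrating the equation for $c_N$ across the layer, we find
\[
\sG=\frac{P^0(P^0-P^1)}{\sum_{k<N}f_{Nk}\,p_k^0}.
\]
Equation \eqref{MS2} becomes $\kappa TT'=\frac52jT-j_E$. If $T'$ vanishes at one point, then $T$ is constant. So $T_0=T_1$ implies $T\equiv T_0$ in Theorem~\ref{T2}. For $N=2$ we are left with $T_0c_2'=f_{12}j_1c_2$, which yields both formulas in Remark~\ref{R}.

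In this last case, the flux law needs no admissibility assumption.

\begin{prop}
Let $\gamma=0$, $N=2$, $T_0=T_1$ and $p_1^0>p_1^1$. There is a constant $C$ such that, for all $\eps,\bar n>0$, every solution satisfies
\[
\frac1{C(1+\Gamma)}\le J_1\le\frac C{1+\Gamma},\qquad\big|f_{12}\,\Gamma J_1-(p_1^0-p_1^1)\big|\le\frac C{\sqrt{1+\Gamma}} .
\]
\end{prop}

\begin{proof}
Let $\Pi(x)=\int m_1v_1^2F_1\dd v$. By \eqref{mom}, $\Pi(0)-\Pi(1)=f_{12}\Gamma J_1$. By \eqref{entropy}, $\mathcal B_0+\mathcal B_1\le J_1\log(p_1^0/p_1^1)$, so $J_1\ge0$. Also $J_1\le C$, because $J_1$ is at most the flux emitted at $x=0$. For $0<\eta\le1$, Young's inequality for the entropy gives
\[
|\Pi(a)-p_1^a|\le\frac{m_1}\eta\Big(\mathcal B_a+\int|v_1|\big(e^{\eta|v_1|}-1-\eta|v_1|\big)M_1^a\dd v\Big)\le C\Big(\frac{\mathcal B_a}\eta+\eta\Big).
\]
Optimizing in $\eta$, we obtain $|f_{12}\Gamma J_1-(p_1^0-p_1^1)|\le C\sqrt{J_1}$. Together with $J_1\le C$, this implies all the stated bounds.
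\end{proof}

\end{document}
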